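# Chaotic Seas of Positive Volume in Conservative Lotka–Volterra and Replicator Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that conservative Lotka–Volterra systems and zero-sum replicator systems can have positive Lyapunov exponents on a set of positive Lebesgue measure. This happens for open sets of systems in the lowest possible dimensions: four species, symmetric games with five strategies, and $3\times3$ bimatrix games. For an explicit family of food chains, the chaotic orbits fill as large a proportion of an energy level as we wish. The proof computes an asymptotic Poincaré map along a face of the phase space and establishes an entropy criterion for maps of this form.

## 1. Introduction

Given a skew-symmetric matrix $B$ and a positive vector $x^*$, Volterra's equations [15]
$$\dot x_i=x_i\sum_j b_{ij}(x_j-x_j^*)\tag{1.1}$$
take the Hamiltonian form $\dot u=B\nabla H(u)$, where $u_i=\log x_i$ and $H=\sum_i(e^{u_i}-x_i^*u_i)+\text{const}$. The replicator equations of zero-sum games have the same structure [1, 8]. We call a point *chaotic* if its orbit has compact closure in the interior of the phase space and a positive Lyapunov exponent. This paper asks whether a randomly chosen point can be chaotic.

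Duarte, Fernandes and Oliva [7] studied the non-integrability of a four species food chain. Alishah, Duarte and Peixe [2] introduced piecewise linear asymptotic Poincaré maps along the edges of a polytope and used them to find horseshoes in Hamiltonian replicator systems. Their computations suggest a chaotic sea, and they propose the ergodic theory of the asymptotic maps as a way to understand these flows. Chaotic seas have also been observed numerically in zero-sum learning [13] and in Volterra systems [5]. Horseshoes, however, have zero volume. To our knowledge, the chaotic set has not been shown to have positive volume for any system in these classes.

Consider the food chain
$$\begin{aligned}\dot x_1&=x_1(x_2-g),&\dot x_2&=x_2(1-\mu-x_1+\mu x_3),\\ \dot x_3&=\mu x_3(x_4-x_2-1),&\dot x_4&=\mu x_4(1-x_3).\end{aligned}\tag{1.2}$$
It has the form (1.1), with $B$ tridiagonal, $b_{12}=1$, $b_{23}=b_{34}=\mu$ and $x^*=(1,g,1,1+g)$. We normalize $H=\sum_i(e^{u_i}-x_i^*u_i)-3$.

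**Theorem A.** *Given $\varepsilon>0$, for every small enough $\mu>0$ there is $g_0>0$ such that, for all $0<g<g_0$, the chaotic points of (1.2) carry a proportion at least $1-\varepsilon$ of the Liouville measure of $\{H=1\}$.*

*For each such $(\mu,g)$, the same holds on $\{\tilde H=1\}$ for $\dot u=\tilde B\nabla\tilde H$, whenever $\tilde B$ is skew-symmetric and close to $B$, and $\tilde H$ is a function $C^\infty$-close to $H$ on a neighborhood of $\{H=1\}$.*

**Theorem B.** *Each of the following classes contains a non-empty open set of systems whose chaotic points have positive Lebesgue measure:*

1. *Volterra systems (1.1) with four species;*
2. *replicator systems with a skew-symmetric $5\times5$ payoff matrix;*
3. *bimatrix replicator systems of zero-sum $3\times3$ games;*
4. *for each $n\ge6$, replicator systems with a skew-symmetric $n\times n$ payoff matrix of rank four.*

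By Pesin's formula [11], the flows in Theorem A have positive metric entropy. The sizes in (1)–(3) are minimal. For smaller sizes the Poisson structure has rank at most two, and compact interior orbits are periodic or stationary.

The mechanism is as follows. For small $g$, orbits spend long periods near the face $x_2=0$. There species 3 and 4 perform many predator–prey cycles, which produces a twist of strength $1/g$. Each period ends with an outbreak of species 2, whose effect converges to a scattering map. The Poincaré map is thus asymptotically a fixed kick followed by a strong twist, as for a ball bouncing on a vibrating table [12].

Such maps expand strongly on most of their domain, but later iterates may undo the expansion. This is the classical difficulty of the standard map, which has many elliptic islands [6]. Positive exponents were obtained for random perturbations of that map by Blumenthal, Xue and Young [4], and for special smooth perturbations by Berger and Turaev [3]. A recent preprint of OpenAI [10] proves positive entropy for the standard map itself at large parameters; see also [14].

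We follow the strategy of [10]. It measures the deficit from maximal growth, uses a four-point inequality, excludes cancellations by comparing matched expansion scales, and decorrelates events across a rapidly expanding orbit segment. The estimates of [10] concern the exact sine recurrence and do not apply here, so we prove everything we need. Four points are new.

- A geometric asymmetry of the kick replaces the trigonometric analysis.
- We allow a boundary layer in which only polynomial bounds are known.
- The decorrelation constant is independent of the size of the kick.
- A direct telescoping argument replaces the limit measures of [10].

Section 2 states the entropy criterion, which is proved in Sections 3–6. Section 7 computes the asymptotic Poincaré map of (1.2) and proves Theorem A. Section 8 proves Theorem B, and Section 9 lists what remains open.

## 2. Kicked Twist Maps

Let $\mathbb D$ be an open round disc of area one with center $o$. Let $(\theta,I)\in\mathbb R/\mathbb Z\times(0,1)$ be polar coordinates with area form $d\theta\wedge dI$, and let $C_I$ denote the circles of constant $I$.

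Fix a non-constant analytic function $\varphi$ on $[0,1)$. Fix also a $C^\infty$ diffeomorphism $J$ of $\mathbb D$ which preserves the area form and is analytic outside $\{o,J^{-1}o\}$. Set
$$A_k(\theta,I)=(\theta+k\varphi(I),I),\qquad K_\pm=I\circ J^{\pm1},\qquad \alpha_\pm=\frac{\partial_IK_\pm}{\partial_\theta K_\pm}.$$

**Definition 2.1.** The map $J$ is *lopsided* on a compact interval $\mathcal I\subset(0,1)$ if, for every $I\in\mathcal I$ and both signs:

- (a) $K_\pm>0$ and $\partial_IK_\pm>0$ on $C_I$, and $K_+-I$ takes both signs on $C_I$;
- (b) $\partial_\theta K_\pm$ has exactly two zeros on $C_I$, they bound arcs of different lengths, and $\pm\partial_\theta K_\pm>0$ inside the longer arc.

The next two lemmas assume this property.

**Lemma 2.2.** *Let $I_\pm\in\mathcal I$, and let $\theta_\pm,\rho_\pm$ be real with $(\rho_+,\rho_-)\ne0$. The function*
$$u\mapsto\rho_+^2\,\partial_\theta^4\alpha_+(\theta_++\rho_+u,I_+)-\rho_-^2\,\partial_\theta^4\alpha_-(\theta_-+\rho_-u,I_-),\tag{2.1}$$
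*where a term with $\rho_\pm=0$ is omitted, does not vanish identically on any interval.*

*Proof.* The function is meromorphic along $\mathbb R$. If one term is omitted, it has poles. Otherwise, if it vanished, then
$$\rho_+^{-2}\alpha_+(\theta_++\rho_+u,I_+)-\rho_-^{-2}\alpha_-(\theta_-+\rho_-u,I_-)$$
would be a polynomial. Its two terms would have the same real poles, and hence the same long gaps between poles. At the ends of a long gap $\alpha_+\to+\infty$ and $\alpha_-\to-\infty$, a contradiction. ∎

The Markov operator $\mathcal M\zeta(I)=\int\zeta(K_+(\theta,I))\,d\theta$ preserves integrals over $(0,1)$.

**Lemma 2.3.** *Suppose $|\mathcal I|\ge1/2$, and let $\zeta\ge0$ be bounded with $\int\zeta>0$. Then the measure of $\{I\in\mathcal I:\mathcal M^j\zeta(I)\ge3\int\zeta\}$ tends to zero as $j\to\infty$.*

*Proof.* Put $v_j=\mathcal M^j\zeta$. The difference $\|v_j\|_2^2-\|v_{j+1}\|_2^2$ is the integral over $I$ of the variance of $v_j(K_+(\cdot,I))$, and it tends to zero.

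By (a) and compactness, there is $c>0$ such that the law of the Lipschitz function $K_+(\cdot,I)$ dominates $c$ times Lebesgue measure on $[I-c,I+c]$, for all $I\in\mathcal I$. Chaining overlapping intervals, we see that $v_j$ minus its mean on $\mathcal I$ tends to zero in $L^2(\mathcal I)$. That mean is at most $2\int\zeta$. ∎

**Definition 2.4.** A sequence of area preserving diffeomorphisms $f=f_k$ of open sets $\Omega=\Omega_k\subset\mathbb D$, indexed by real numbers $k\to\infty$, is *$W$-admissible* if:

- (a) the derivatives of order at most five of $f^{\pm1}$ on $\Omega$, and of $A_k^{\pm1}$ on the circles meeting $\Omega$, are bounded by $k^W$;
- (b) every compact subset of $\mathbb D$ is eventually contained in $\Omega$, and $J_k:=A_k^{-1}\circ f$ converges to $J$ in $C^5$ on compact sets.

**Theorem 2.5.** *Given $W$ and $\varepsilon>0$, there is $\kappa>0$ with the following property. If $J$ is lopsided on an interval of length greater than $1-\kappa$ and $(f_k)$ is $W$-admissible, then for large $k$ the upper Lyapunov exponent of $f_k$ is at least $0.9\log k$ on a set of area at least $1-2\varepsilon$.*

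It is essential that $\kappa$ does not depend on $J$. We now fix the objects used in the proof.

**Choice of constants.** A constant is *structural* if it depends only on $W$. In Sections 2–6 the letter $C$ denotes structural constants. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $k\to\infty$. They may depend on all the choices below, but are uniform in orbits and times.

Let $\mathcal G$ be the open set of points $z\notin\{o,J^{-1}o\}$ where $\partial_\theta K_+$, $\varphi'(I)$ and $\varphi'(K_+)$ are non-zero. By analyticity it has full area. Note that $\partial_\theta K_-(Jz)=-\partial_\theta K_+(z)$. Given $\kappa$, we make the following choices in order.

1. Choose an open set $S_1$ of area greater than $1-3\kappa$, with compact closure in $\mathcal G$, on which $I,K_+\in\mathcal I$. Choose $r,r'>0$ such that, along every circle arc of $\theta$-length $r$ starting in $J(\overline{S_1})$, the function $\partial_\theta K_-$ varies by a factor less than $2$, and $K_-$ changes by more than $2r'$.
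2. Choose a finite continuous partition of unity $(\zeta_i)$ on $[0,1]$, with supports of diameter less than $r'$. By Lemma 2.3, choose $m\ge2$ such that the open set $X=\{I:\mathcal M^{m-1}\zeta_i(I)<3\int\zeta_i\text{ for all }i\}$ satisfies $|\mathcal I\setminus X|<\kappa$.
3. Choose a smooth $\chi_S:\mathbb D\to[0,1]$ with compact support $S\subset S_1\cap K_+^{-1}X$ and $\int\chi_S>1-5\kappa$.
4. Choose a smooth $\chi_G:\mathbb D\to[0,1]$ with compact support $G$, where $S\subset G\subset\mathcal G$. In Section 6 we take $\int\chi_G$ very close to one.

**Charts.** To each point we attach an area preserving chart. It is Cartesian on a small neighborhood of $o$ whose closure misses the circles meeting $G\cup JG$, and is $(\theta,I)$ elsewhere. Norms are taken in these charts. Changes of chart have derivatives $O(1)$.

Put $\bar f=A_k^{-1}J_k^{-1}$, which is conjugate to $f^{-1}$. In the $C^4$ topology, near $G$ and $JG$ respectively,
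$$k^{-1}Df\to\varphi'(K_+)\,\partial_\theta\otimes dK_+,\qquad k^{-1}D\bar f\to-\varphi'(K_-)\,\partial_\theta\otimes dK_-.\tag{2.2}$$
Let $M\ge k$ be a fixed multiple of $k$ which bounds $\|Df\|$ and $\|D\bar f\|$ there. After a structural increase of $W$, we have $W\ge2$, and $M^W$ bounds the first five derivatives of $f^{\pm1}$, $\bar f^{\pm1}$ and $A_k^{\pm1}$.

**The deficit.** Let $\mathbb P$ be normalized area on $\Omega$, and write $z_j=f^jz$. For integers $a\le b$ define
$$\beta_j=1-\chi_S(z_j)\prod_{i=1}^m\chi_G(z_{j+i}),\qquad L(a,b)=\sum_{a\le j<b}(1+W\beta_j),$$
$$d(a,b)=d(b,a)=\log_M\|Df^{b-a}(z_a)\|,\qquad D(a,b)=L(a,b)-d(a,b).$$
These arrays are stationary. Since $\beta_j=1$ when $z_j\notin S$,
$$\sum_{a\le j<b}\beta_j\le D(a,b),\qquad b-a\le L(a,b)\le b-a+WD(a,b).\tag{2.3}$$

The function $d$ is a pseudometric on $\mathbb Z$. Write $(a|c)_b=\frac12\big(d(a,b)+d(b,c)-d(a,c)\big)$. For $a\le b\le c$,
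$$D(a,c)=D(a,b)+D(b,c)+2(a|c)_b.\tag{2.4}$$
Thus $D$ increases with the interval, by at most $3W$ per step. Substituting $d=L-D$ also gives
$$(b|c)_a\ge b-a-D(a,c),\qquad(a|b)_c\ge c-b-D(a,c).\tag{2.5}$$

Finally, $2\log\|T\|$ is the hyperbolic distance from $i$ to $Ti$ for $T\in SL(2,\mathbb R)$. Gromov hyperbolicity of the hyperbolic plane gives, for all integers $a,b,c,t$,
$$(a|c)_t\ge\min\{(a|b)_t,(b|c)_t\}-\xi,\qquad\xi=O(1/\log M).\tag{2.6}$$

## 3. Expanded Curves

In this section we describe the images of a straight line along an orbit segment with small deficit.

Let $z\in\Omega$ and let $v$ be a Cartesian unit vector. Put $\gamma_0(s)=z+sv$. The *forward ray* and the *backward ray* of length $n$ are the sequences of curves
$$\gamma_j=f^j\circ\gamma_0\qquad\text{and}\qquad\gamma_j=J_k\circ f^{-j}\circ\gamma_0\qquad(1\le j\le n).$$
Upper signs will refer to the forward ray. We call the map $T_j$ taking $\gamma_j$ to $\gamma_{j+1}$ *step* $j$. It is $f$ for the forward ray. For the backward ray it is $A_k^{-1}$ if $j=0$, and $\bar f$ otherwise.

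We read $\gamma_0$ in the Cartesian chart and the other $\gamma_j$ in the chart of $\gamma_j(0)$. Set $\Lambda_j=|\gamma_j'(0)|$.

Step $j$ is *clean* if $j\ge1$, $z_{\pm j}\in G$, and $\gamma_j'(0)$ has slope $|dI/d\theta|\le k^{-1/2}$. Otherwise it is *dirty*. By (2.2), a clean step expands by a factor in $[M^{0.99},M]$ and produces a slope $O(1/k)$.

An index $a$ is *regular* if, in every interval of steps containing $a$, the proportion of dirty steps is at most $\sigma$. Here $\sigma>0$ is a small structural constant, fixed in Lemma 3.2.

**Lemma 3.1.** *Suppose $|Df^{\pm n}(z)v|\ge M^{-1}\|Df^{\pm n}(z)\|$, and let $\Delta$ be the deficit between times $0$ and $\pm n$. Then $\Lambda_n\ge M^{n-\Delta-C}$, and all but $C(\Delta+1)$ indices are regular.*

*Proof.* The first claim follows from (2.3). Also by (2.3), at most $\Delta+2$ steps have $j=0$ or $z_{\pm j}\notin G$. These expand by at most $M^W$, and the others by at most $M$. Hence at most $C(\Delta+1)$ steps expand by less than $M^{0.9}$.

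If a step with $j\ge1$ and $z_{\pm j}\in G$ expands by at least $M^{0.9}$, its image has slope $O(M^{-0.9})$. So there are at most $C(\Delta+1)$ dirty steps. By the covering lemma for intervals, the number of irregular indices is at most $3/\sigma$ times this. ∎

Let $\perp$ denote the positive quarter turn. Define $\tau_j(s)$ by requiring that the derivative of the first $j$ steps at $\gamma_0(s)$ send $v^\perp+\tau_j(s)v$ to a vector orthogonal to $\gamma_j'(s)$. By area preservation, this vector is $(\gamma_j')^\perp/|\gamma_j'|^2$. Applying $DT_j$ gives
$$\tau_{j+1}-\tau_j=-\frac{R_j(\gamma_j,\gamma_j'/|\gamma_j'|)}{|\gamma_j'|^2},\qquad R_j(\cdot,e)=\frac{\langle DT_j\,e^\perp,DT_j\,e\rangle}{|DT_j\,e|^2}.\tag{3.1}$$

**Lemma 3.2.** *For a suitable structural $\sigma$ and some $r_0>0$ independent of $k$, every regular index $a$ has the following properties.*

1. *$\Lambda_j\le M^{-0.9(a-j)}\Lambda_a$ for $j\le a$, and $\Lambda_j\ge M^{0.9(j-a)}\Lambda_a$ for $j\ge a$.*
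2. *For $|s|\le1/\Lambda_a$ and $j\le a$, the curves are defined and $|\gamma_j'(s)|=(1+o(1))\Lambda_j$. On $[-1,1]$ the curve $u\mapsto\gamma_a(u/\Lambda_a)$ has slope $O(1/k)$ and is $o(1)$-close in $C^5$ to a unit speed circle arc.*
3. *For $|s|\le r_0/\Lambda_a$, we have $\tau_{a+1}''''(s)=-\Lambda_a^2\big(\partial_\theta^4\alpha_\pm(\gamma_a(s))+o(1)\big)$.*
4. *$|\tau_n(0)-\tau_{a+1}(0)|\le M^{-1.7}\Lambda_a^{-2}$.*

*Proof.* There are at most $2\sigma|a-j|$ dirty steps between $j$ and $a$, inclusive. Each contracts by at most $M^W$, which gives (1). In particular, a dirty step $j$ satisfies $|a-j|\ge1/(2\sigma)$.

For (2), put
$$N_j(s)=1+\max_{2\le i\le5}\big(|\gamma_j^{(i)}|/|\gamma_j'|^i\big)^{1/(i-1)}.$$
Work on the maximal interval around zero, within $|s|\le1/\Lambda_a$, on which the curves are defined and $|\gamma_j'(s)-\gamma_j'(0)|\le k^{-1/2}\Lambda_j$ for all $j\le a$. There $\gamma_j$ has length $O(M^{-0.9(a-j)})$.

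The chain rule gives $N_{j+1}\le M^{4W}N_j$ at every step. At a clean step $j<a$, the first five derivatives of $T_j$ are $O(k)$ and the expansion is comparable to $k$. Hence
$$N_{j+1}\le1+O(N_j/k)\le\max\{2,M^{-0.9}N_j\}.$$
Since $N_0=1$, for small $\sigma$ we obtain
$$N_j\le2\max_{i\le j}M^{2\sigma(4W+1)(a-i)-0.9(j-i)}\le2M^{0.01(a-j)},\qquad N_a=1+O(M^{-0.99}).$$

Integrating $|\gamma_j''|\le(N_j-1)|\gamma_j'|^2$ yields $|\gamma_j'(s)-\gamma_j'(0)|=O(M^{-0.89})\Lambda_j$, which improves the assumed bound. Also, $\gamma_a$ stays in a fixed compact subset of $\mathbb D$. By invariance of $\Omega$, none of the curves can reach the boundary of its domain. So the interval is all of $|s|\le1/\Lambda_a$, and (2) follows.

Along the curves, the derivatives of $R_j$ of order at most four are $O(1)$ at clean steps. At dirty steps they are at most $M^C$, with $C$ independent of $\sigma$. For small $\sigma$ they are therefore always $O(M^{0.01|a-j|})$. For $j<a$, the fourth derivative of (3.1) is then
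$$O\big(M^{0.01(a-j)}N_j^4\Lambda_j^2\big)=O\big(M^{-1.7(a-j)}\Lambda_a^2\big).$$
These terms sum to $o(\Lambda_a^2)$, and $\tau_0=0$.

By (2.2), $R_a$ converges in $C^4$ to $dK_\pm(e^\perp)/dK_\pm(e)$, near $G$ or $JG$ and near the direction $\partial_\theta$. In that direction the limit equals $\alpha_\pm$. Together with (2), this gives (3) for small $r_0$. Summing (3.1) over $j>a$ at $s=0$, and using (1), gives (4). ∎

## 4. Cancellations

We next show that two strongly expanding segments rarely undo each other. The matching and covering scheme is that of [10, Section 3]. Our local obstruction is Lemma 2.2.

**Proposition 4.1.** *There are structural $\delta>0$ and $n_0$ such that, for large $k$ and all $n\ge n_0$,*
$$\mathbb P\{D(-n,0)\le\delta n,\ D(0,n)\le\delta n,\ d(-n,n)\le\delta n\}\le2^{-n}.$$

*Proof.* Let $z$ belong to the event. Among three fixed directions at mutual angles $\pi/3$, one gives a vector $v$ to which Lemma 3.1 applies for both rays. We distinguish the rays by superscripts $\pm$.

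The backward image of $v^\perp+\tau_n^-v$ has length $1/\Lambda_n^-$. Its forward image has length at least $|\tau_n^+-\tau_n^-|\Lambda_n^+$. Hence, for small $\delta$ and large $n$,
$$|\tau_n^+-\tau_n^-|\le\frac{M^{\delta n+C}}{\Lambda_n^+\Lambda_n^-}\le M^{-1.9n}.\tag{4.1}$$

*Matching.* Call an index $a$ *usable* if it is regular and $z_{\pm a}\in S$. On each ray, all but $C\delta n$ indices are usable.

For each multiple $y$ of three in $[3,n/2]$, consider on each ray the first index with $\log_M\Lambda_j\ge y$, together with its predecessor. Each index occurs for at most $C$ values of $y$. Thus all four indices are usable for at least $\nu=\lceil n/10\rceil$ values of $y$.

For such a $y$, the four logarithms bound two intervals of length at most one, both containing $y$. So an endpoint of one is within $1/2$ of an endpoint of the other. We obtain usable indices $a_1^\pm,\dots,a_\nu^\pm$ such that, with $\lambda_i=\max_\pm\Lambda^\pm_{a_i^\pm}$,
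$$\min_\pm\Lambda^\pm_{a_i^\pm}\ge M^{-1/2}\lambda_i,\qquad\lambda_{i+1}\ge M\lambda_i,\qquad1\le\lambda_i\le M^{n/2+1}.\tag{4.2}$$
By Lemma 3.2(1), both index sequences increase. There are therefore at most $4^n$ possible patterns of indices.

*Local estimate.* Fix $v$, a line parallel to $v$, and a pattern. Let $E$ be the set of points of this line with the properties above, identified with their parameters $s$. Put $F_i=\tau^+_{a_i^++1}-\tau^-_{a_i^-+1}$. By (4.1), (4.2) and Lemma 3.2(4), we have $|F_i|\le3M^{-0.7}\lambda_i^{-2}$ on $E$.

Given $s_0\in E$, put $\lambda=\lambda_i(s_0)$ and rescale:
$$\hat F(u)=\lambda^2F_i(s_0+u/\lambda),\qquad\hat E=\{|u|\le r_0:s_0+u/\lambda\in E\}.$$
By Lemma 3.2(2), $\lambda_i=(1+o(1))\lambda$ throughout this window, so $\hat F=o(1)$ on $\hat E$. By Lemma 3.2(3), $-\hat F''''$ is uniformly $o(1)$-close to a function (2.1) with $\max|\rho_\pm|=1$.

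We claim that the $M^{-1}$-neighborhood of $\hat E$ has measure $o(1)$. Otherwise, take a sequence of counterexamples along which the parameters in (2.1) converge and the closures of $\hat E$ converge in the Hausdorff metric. By Lemma 2.2, the limit of $\hat F''''$ has finitely many zeros in $[-r_0,r_0]$.

An interval without zeros cannot contain five points of the limit set. Indeed, the fourth divided differences of $\hat F$ at approximating points of $\hat E$ would tend to zero, contrary to the mean value theorem. The limit set is thus finite, which proves the claim.

*Covering.* Let $V_i$ be the union of the open intervals of radius $r_0/(10\lambda_i(s))$ centered at points $s\in E$. Choose a disjoint subfamily whose fivefold enlargements cover $V_i$. Applying the claim at each selected center, and using (4.2), gives $|V_{i+1}|\le o(1)|V_i|$.

Hence $|E|\le C\,o(1)^{\nu-1}$. Integrate over parallel lines, and sum over directions and patterns. The probability is at most $C4^no(1)^{\nu-1}$, which is at most $2^{-n}$ for large $k$. ∎

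## 5. Decorrelation

In this section we compare deficits on the two sides of an expanding segment. A single kick may change $I$ very little, so we let $m$ kicks act between the two sides.

A *flat arc* is a $C^1$ graph over a $\theta$-interval of length at most one, with slope at most $k^{-1/2}$. It is a *turn* if that length equals one. We write $I(\Gamma)$ for the value of $I$ at the initial point of $\Gamma$.

**Lemma 5.1.** *Let $\zeta$ be a non-negative combination of finitely many fixed non-negative bounded continuous functions on $[0,1)$, and let $c$ be the sum of its coefficients. Suppose $\psi\ge0$ satisfies $\int_\Gamma\psi\,d\theta\le\zeta(I(\Gamma))+o(c)$ on every turn. Then on every flat arc*
$$\int_\Gamma1_G\,(\psi\circ f)\,d\theta\le\int_\Gamma\zeta\circ K_+\,d\theta+o(c).$$
*On a turn, the left side is at most $\mathcal M\zeta(I(\Gamma))+o(c)$.*

*Proof.* We may assume that $\Gamma$ meets $G$. Near $G$, the derivative of $\theta\circ f$ along $\Gamma$ is $k(\varphi'(K_+)\partial_\theta K_++o(1))$.

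Extend $\Gamma$ by $O(1/k)$ at both ends. We can then cover $\Gamma\cap G$ by non-overlapping subarcs of length $O(1/k)$, each mapped onto a turn with distortion $1+o(1)$. Apply the hypothesis to these turns and sum. Uniform continuity on compact sets gives both bounds. ∎

**Proposition 5.2.** *After decreasing the structural constant $\delta$ and increasing $n_0$ in terms of $W$ and $m$, the following holds for large $k$. Let $a'<a<b<b'$ with $n=b-a\ge n_0$. Let $Y_1,Y_2\subset\mathbb R$ be intervals, with closed $1$-neighborhoods $Y_1^+,Y_2^+$. Then*
$$\begin{aligned}&\mathbb P\{D(a',b)\le\delta n,\ D(a,b')\le\delta n,\ D(a',a)\in Y_1,\ D(b,b')\in Y_2\}\\&\qquad\le C\,\mathbb P\{D(a',a)\in Y_1^+\}\;\mathbb P\{D(b,b')\in Y_2^+\}.\end{aligned}$$

*Proof.* For an orbit in the event, choose Cartesian basis vectors $v_1,v_2$ satisfying Lemma 3.1 for the forward ray from time $a'$ to $b$ and the backward ray from $b'$ to $a$, respectively. For small $\delta$, at least half of the integers $t\in[a+n/4,a+n/2]$ have the following properties:

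- time $t$ is regular for the forward ray;
- time $t+m$ is regular for the backward ray;
- $\beta_t<1$ and $\beta_{t+m}<1$.

At the cost of a factor eight, we may therefore fix $t,v_1,v_2$. Let $E_1,E_2\subset S$ be the sets of positions of the remaining orbits at times $t$ and $t+m$. Define
$$\psi_0=1_{E_2},\qquad\psi_{j+1}=1_G\,(\psi_j\circ f).$$
It suffices to bound $\int_{E_1}\psi_m$. Let $E_1^+$ and $E_2^+$ be the two events on the right of the statement, viewed at times $t$ and $t+m$ respectively.

*Saturation.* The vector fields $Z_1=(f^{t-a'})_*v_1$ and $Z_2=(f^{t+m-b'})_*v_2$ on $\Omega$ preserve area. Lemma 3.2(2) describes an arc of $Z_1$ through each point of $E_1$. It also describes the $J_k$-image of an arc of $Z_2$ through each point of $E_2$.

Iterate the first arc to the times in $[a',a+m]$, and the second to the times in $[b,b'+m]$. By Lemma 3.2(1)–(2), the sum of the resulting lengths is at most $M^{-n/5}$ when $n\ge n_0(W,m)$.

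Along the first arc, the product of derivatives from $a'$ to $a$ therefore changes by at most $M^{L(a',a)+W+1-n/5}$. Its norm at the center is at least $M^{L(a',a)-\delta n}$. The sum of the $\beta_j$ changes by $o(1)$. Thus $D(a',a)$ changes by less than one, and the arc lies in $E_1^+$. Likewise the second arc lies in $E_2^+$.

*The future side.* Let $\Gamma$ be a turn and let $|I'-I(\Gamma)|<r'$. By the choice of $r$ and $r'$, the $Z_2$-arcs through $\Gamma\cap E_2$ reach $C_{I'}$. On the way they are uniformly transverse to the circles, and $dI(Z_2)$ varies by a factor at most $2+o(1)$.

The resulting holonomy is injective on each half of $\Gamma$, and it preserves the flux of $Z_2$. Measuring lengths by $d\theta$, we get
$$|\Gamma\cap E_2|\le6\,|C_{I'}\cap E_2^+|.$$
Let $c_i$ be the average of the right side over $I'$ with weight $\zeta_i$, and put $\zeta=\sum_ic_i\zeta_i$. Then
$$\int_\Gamma\psi_0\,d\theta\le\zeta(I(\Gamma)),\qquad\int\zeta=6|E_2^+|,\qquad\sum_ic_i=O(|E_2^+|).$$

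Fix $r_1>0$, independent of $k$, so small that $K_+\in X$ on all flat arcs of half-length $r_1$ centered in $S$. On $X$ we have $\mathcal M^{m-1}\zeta\le18|E_2^+|$. Applying Lemma 5.1 $m$ times gives, on each such arc,
$$\int_\Gamma\psi_m\,d\theta\le40\,r_1|E_2^+|.\tag{5.1}$$

*The past side.* Let $\phi_s$ be the local flow of $Z_1/|Z_1|$. For $0\le s\le r_1$ it maps $E_1$ into $E_1^+$. Its Jacobian there is $1+o(1)$, because $Z_1$ preserves area and $|Z_1|$ is nearly constant on each arc. Change variables by $\phi_s$ and average over $s$. With $E'=\bigcup_{0\le s\le r_1}\phi_sE_1\subset E_1^+$, estimate (5.1) gives
$$\int_{E_1}\psi_m\le\frac2{r_1}\int_{E'}\int_0^{r_1}\psi_m(\phi_{-s}z)\,ds\,dz\le100\,|E_1^+|\,|E_2^+|.$$
Since the area of $\Omega$ tends to one, the proposition follows. ∎

## 6. Growth at All Scales

We now prove Theorem 2.5. Put
$$e_n=\mathbb E\,D(0,n)/n,\qquad\bar e_N=\max_{n\le N}e_n.$$
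We will bound $\bar e_N$ by a small initial error plus a multiple of $\bar e_{6N}^{\,2}$.

Let $Y_t$ be the largest $n\ge n_0$ for which the event of Proposition 4.1, centered at time $t$, occurs. Set $Y_t=n_0$ if there is none. Then $\mathbb P\{Y_t\ge n\}\le2^{1-n}$ for $n>n_0$.

**Lemma 6.1.** *For $a\le b\le c$ we have $D(a,c)\le C_1\big(D(a,b)+D(b,c)+Y_b\big)$, with $C_1$ structural. Consequently*
$$\bar e_{2N}\le C(\bar e_N+n_0/N).\tag{6.1}$$

*Proof.* Put $\Delta=D(a,b)+D(b,c)+1$ and $n=\lfloor(a|c)_b-W\Delta\rfloor$. By (2.3), $n\le\min\{b-a,c-b\}$.

Suppose $n\ge(W+2)\Delta/\delta$. By (2.5) and two applications of (2.6), $(b-n\,|\,b+n)_b\ge n-\Delta$. By (2.3), $d(b-n,b+n)\le(W+2)\Delta\le\delta n$. Hence $n\le Y_b$.

In every case, then, $(a|c)_b\le Y_b+C\Delta$, and (2.4) gives the first claim. For (6.1), halve the interval and take expectations. ∎

Fix a structural $\eta>0$ with $\eta\le\delta/100$ and $100C_1W\eta\le1$. Let $\varepsilon_1<\eta$ be positive. Let $n_1$ be a power of two, large in terms of $W$, $n_0$ and $\varepsilon_1$. For now assume the initial estimate
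$$\mathbb P\{D(-n,n)>\varepsilon_1n\text{ for some }1\le n\le n_1\}\le\varepsilon_1.\tag{6.2}$$
It implies $\bar e_{n_1}\le C\varepsilon_1$.

Let $F_n$ be the event
$$\min\{D(-n,0),D(0,n)\}\le\eta n,\qquad\min\{D(-2n,0),D(0,2n)\}>2\eta n.$$

**Lemma 6.2.** *There is a structural $\varepsilon_0>0$ such that, if $\bar e_{6N}\le\varepsilon_0$, then*
$$\sum_n\mathbb P(F_n)\le C(\varepsilon_1+\bar e_{6N}^{\,2}),$$
*where the sum is over powers of two in $[n_1,N]$.*

*Proof.* Put $t_l=\mathbb P\{\eta l/5\le D(0,l)\le16\eta l\}$.

*Reduction to $t_l$.* On $F_n$, after one of two time translations,
$$D(0,n)\le\eta n,\qquad D(-2n,n)>2\eta n,\qquad D(0,3n)>2\eta n.$$
Use a grid of spacing $n/Q$, where $Q\ge3W/\eta$ is a structural power of two. There are grid points $a'\in[-2n,0)$ and $b'\in(n,3n]$ such that $D(a',n)$ and $D(0,b')$ lie in $(2\eta n,3\eta n]$.

By (2.4), $D(a',0)+2(a'|n)_0$ lies in $(\eta n,3\eta n]$. By (2.5) and (2.6), $(a'|n/4)_0\ge(a'|n)_0-\xi$. Hence $D(a',n/4)\ge\eta n-2\xi$. Symmetrically, $D(3n/4,b')\ge\eta n-2\xi$.

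Apply Proposition 5.2 with $a=n/4$ and $b=3n/4$, and bound its second factor by Markov's inequality. This gives
$$\mathbb P(F_n)\le C\,\bar e_{3n}\sum_lt_l,\tag{6.3}$$
where $l$ ranges over the multiples of $n/Q$ in $[n/4,9n/4]$.

*Bounding $t_l$.* Let $B_l$ be the event that
$$|D(0,l)-D(l,2l)|>\eta l/100\quad\text{or}\quad D(0,2l)-D(0,l)-D(l,2l)>\eta l.$$
Let $q_j$ be the probability that $\eta l/5-j\le D(0,l)\le16\eta l+j$.

Suppose these inequalities hold with $0\le j\le\eta l/10$, and that neither $B_l$ nor its translate by $l$ occurs. Then $D(0,2l)$ and $D(l,3l)$ are at most $\delta l$, while $D(2l,3l)\ge0.08\,\eta l$. Proposition 5.2 and Markov's inequality give
$$q_j\le2\mathbb P(B_l)+Ce_l\,q_{j+1}.$$
Choose $\varepsilon_0$ so that $Ce_l\le1/2$. Iteration yields
$$t_l\le4\mathbb P(B_l)+2^{-\eta l/10}.\tag{6.4}$$

*Summing over scales.* The function $\Theta(s)=s-s^2/(12W)$ is uniformly concave on $[0,3W]$, with $\Theta'\ge1/2$ there. By (2.4),
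$$\mathbb P(B_l)\le C\left[\mathbb E\,\Theta\Big(\frac{D(0,2l)}{2l}\Big)-\mathbb E\,\Theta\Big(\frac{D(0,l)}l\Big)\right].$$
As $n$ varies, the lengths $l$ in (6.3) form at most $3Q$ geometric progressions of ratio two. On each, the right side telescopes to at most $C\bar e_{6N}$. The exponential terms in (6.4) sum to less than $\varepsilon_1$ for large $n_1$. ∎

Let $\mathcal R_N$ be the event that $D(-l,0)\le l/10$ for all $1\le l\le N$.

**Lemma 6.3.** *If $N\ge n_1$ and $\bar e_{6N}\le\varepsilon_0$, then*
$$\bar e_N+\mathbb P(\mathcal R_N^c)\le C_2(\varepsilon_1+\bar e_{6N}^{\,2}),$$
*with $C_2$ structural.*

*Proof.* Call a time $t$ *exceptional* if $Y_t>\eta n_1$, or if $D(t-n,t)$ and $D(t,t+n)$ both exceed $\eta n$ for some power of two $n\in[n_1,2N]$. Consider the least such $n$. By (6.2) and Lemma 6.2, a given time is exceptional with probability at most $C(\varepsilon_1+\bar e_{6N}^{\,2})$.

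Suppose that $[a,b]$ has length $l\in(n_1,N]$ and contains at most $\eta l$ exceptional times. We claim that $D(a,b)\le l/10$. Let $t^*$ be the last time in $[a,b]$ with $D(a,t^*)\le2\eta l$. If all later times in the interval are exceptional, the claim follows from the bound $3W$ per step.

Otherwise, let $t$ be the first non-exceptional time after $t^*$. Then
$$2\eta l<D(a,t)\le2\eta l+3W(\eta l+1).$$
Take a power of two $n\in[l,2l)$. Since $D(t-n,t)>\eta n$, we have $D(t,b)\le D(t,t+n)\le2\eta l$. Lemma 6.1, applied at $t$, proves the claim.

The maximal ergodic inequality, together with (6.2) for $l\le n_1$, now gives the bound on $\mathbb P(\mathcal R_N^c)$.

To bound $\bar e_N$, suppose that $1\le t<N$ and that the translate of $\mathcal R_N$ to time $t$ occurs. By (2.5), $(t-i\,|\,t-i-1)_t\ge0.8\,i$ for $1\le i<t$. Repeated use of (2.6) gives
$$(t-1\,|\,0)_t\ge\min_{i\ge1}(0.8-\xi)i\ge0.7.$$

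If $D(t-1,t+1)\le1$, then $(t-1\,|\,t+1)_t\le1/2$, and (2.6) forces $(0\,|\,t+1)_t\le(t-1\,|\,t+1)_t+\xi$. Using (2.4) in this case, and the bound $3W$ otherwise, we obtain
$$D(0,t+1)-D(0,t)\le3W\,D(t-1,t+1)+2\xi.$$
This also holds trivially for $t=0$. At all other times the increment is at most $3W$. Summing gives $\bar e_N\le6We_2+2\xi+3W\,\mathbb P(\mathcal R_N^c)$, and $\xi\le\varepsilon_1$ for large $k$. ∎

*Proof of Theorem 2.5.* We may assume that $\varepsilon$ is small in terms of $W$. Suppose $N\ge n_1\ge n_0/\varepsilon$ and $\bar e_N\le\varepsilon$. By (6.1), $\bar e_{16N}\le C\varepsilon\le\varepsilon_0$. Lemma 6.3 gives
$$\bar e_{2N}+\mathbb P(\mathcal R_{2N}^c)\le C_2(\varepsilon_1+C^2\varepsilon^2)\le\varepsilon,$$
provided $\varepsilon_1$ is small in terms of $W$ and $\varepsilon$.

Starting at $N=n_1$, induction shows that $\bigcap_N\mathcal R_N$ has probability at least $1-\varepsilon$. On this set $\|Df^{-n}\|\ge M^{0.9n}$ for all $n$. The forward and backward upper exponents agree almost everywhere, so the conclusion follows.

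It remains to arrange (6.2). If $z_j\in G$ for all $|j|\le n_1$, then (2.2), applied to the vector $\partial_\theta$ at time $-n$, gives $d(-n,n)\ge2n(1-o(1))$ for $n\le n_1$. Hence
$$D(-n,n)\le W\sum_{-n\le j<n}\beta_j+o(n).$$
By the maximal ergodic inequality, the probability in (6.2) is at most
$$(2n_1+1)\,\mathbb P(G^c)+\frac C{\varepsilon_1}\Big(\kappa+m\big(1-{\textstyle\int}\chi_G\big)\Big).$$

Take $\kappa$ to be a small structural multiple of $\varepsilon_1^2$. It depends only on $W$ and $\varepsilon$. The numbers $m,n_0,n_1$ are then determined without reference to $G$. Finally, choose $\int\chi_G$ close enough to one, and then $k$ large. ∎

## 7. Asymptotic Poincaré Maps

In this section we show that the Poincaré maps of (1.2) satisfy the criterion. Put
$$p=u_1,\quad q=-u_2-u_4,\quad z=(u_3,u_4),\quad U(s)=e^s-1-s.$$
With $h(z)=U(u_3)+U(u_4)$, $V(z)=e^{-u_4}$ and $w=e^{-q}$, the system becomes
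$$H=U(p)+gq+h(z)+wV(z),$$
$$\dot q=U'(p),\qquad\dot p=wV-g,\qquad\dot u_3=\mu\,\partial_{u_4}H,\qquad\dot u_4=-\mu\,\partial_{u_3}H.\tag{7.1}$$

The function $h$ is analytic and strictly convex, with a non-degenerate minimum. The classical analytic action-angle normal form identifies $\{h<1\}$ with $\mathbb D$, with constant Jacobian. In these coordinates $h=h(I)$ with $h'>0$, and the uncoupled motion is $\dot\theta=\mu\omega(I)$ with $\omega>0$. Both functions are analytic on $[0,1]$.

Let $p_-(I)<0<p_+(I)$ solve $U(p_\pm)=1-h(I)$, and put
$$\ell=p_+-p_-,\qquad k=1/g,\qquad\varphi=\mu\omega\ell.$$
The function $\varphi$ is positive and tends to zero as $I\to1$, so it is not constant. Let $A^\pm$ be the twist by the angle $k\mu\omega|p_\pm|$. Then $A_k=A^-A^+$.

For small $g$, the variables $p$ and $z$ are bounded on $\{H=1\}$, and $0<V_0\le V\le V_1$ there, with constants independent of $g$ and $\mu$. Consider the cross section
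$$\Sigma=\{H=1,\ p=0,\ w<g/(2V_1)\}.$$
On it $\partial_qH=-\dot p>g/2$, so $z$ is a coordinate on $\Sigma$. The first return map $P$ preserves area in this coordinate.

**Lemma 7.1.** *As $g\to0$, the maps $(A^+)^{-1}P(A^-)^{-1}$ converge in $C^\infty$, on compact subsets of $\mathbb D$, to an area preserving diffeomorphism $J$. This map is analytic outside $\{o,J^{-1}o\}$. As $\mu\to0$,*
$$h\circ J^{\pm1}=h\mp\mu\,\ell\,(x_3-1)+O(\mu^2)\tag{7.2}$$
*in $C^2$ on compact sets.*

*Proof.* Let $\Phi^t$ be the flow of $H$, and $\Psi^t$ the flow of $H-wV$. Under $\Psi^t$, the point $z$ rotates and $p$ becomes $p-gt$. For $|t|\le\mathrm{const}/g$, the derivatives of $\Psi^t$ on compact sets grow at most polynomially in $t$, uniformly in $g\ge0$ and $\mu\in[0,1]$.

Start in a compact subset of $\{p\neq0\}$, and let $t$ have the sign of $p$. The coordinate $q$ is concave along $\Psi^t$. Hence, for some $c>0$, it is at least $c|t|-1/c$ as long as $|t|\le(|p|+c)/g$.

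The curves $\Psi^{-t}\Phi^tZ$ solve the equation with Hamiltonian $(wV)\circ\Psi^t$. In the range just described, this vector field and all its derivatives in $(Z,\mu)$ are therefore bounded by
$$\mathrm{const}\cdot e^{-c|t|/2}.\tag{7.3}$$

*The limit map.* Let $g=0$, so that $\dot p>0$. If $p$ stayed non-positive, then $w$ would be non-decreasing and $p$ would be unbounded. So $p$ becomes positive and $q\to\infty$ linearly. The same argument applies in backward time.

Write $Z^\pm(z)$ for the point with $q=0$, $p=p_\pm$ and the given $z$. By (7.3), there is a unique $Z$ with $\Psi^{-t}\Phi^tZ\to Z^-(z)$ as $t\to-\infty$. As $t\to+\infty$, this curve converges to a point on the $\Psi$-orbit of a unique $Z^+(z')$. Define $J(z)=z'$. This map is smooth in $(z,\mu)$, and reversing time constructs its inverse.

*Convergence.* For $g>0$, the point $\Psi^{p_-/g}Z^-(z)$ has $p=0$ and planar coordinate $(A^-)^{-1}z$. It is exponentially close, in terms of $1/g$ and with all derivatives, to the corresponding point of $\Sigma$.

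Follow the latter point until it returns to $\Sigma$, counting time so that it starts at $t=p_-/g$. By (7.3), the times $|t|\ge t_0$ contribute uniformly little to $\Psi^{-t}\Phi^t$ when $t_0$ is large. On $[-t_0,t_0]$ the flow depends smoothly on $g$. Thus the final value of $\Psi^{-t}\Phi^t$ converges, with all derivatives, to its value for $g=0$.

Move this final value along $\Psi$ to $q=0$. Up to exponentially small errors we obtain a point $Z^+(z'_g)$, with $z'_g\to J(z)$, and the return point has coordinate $A^+z'_g$. The errors remain negligible after composition with the twists, whose derivatives are polynomial in $1/g$. This proves the convergence, and hence that $J$ preserves area.

*Analyticity.* Let $g=0$ and $\mu>0$. On a tail of an orbit along which $I$ has a positive limit, use $\theta$ as the independent variable:
$$\frac{dI}{d\theta},\ \frac{dp}{d\theta}=O(e^{-q}),\qquad\frac{dq}{d\theta}=\frac{U'(p)}{\mu\omega(I)}+O(e^{-q}).$$
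For nearby complex initial data and real increments of $\theta$, the real part of $q$ still grows linearly. So $I$, $p$ and $\theta-q\mu\omega(I)/U'(p)$ converge uniformly, and their limits are analytic. On the two tails these limits give $z$ and $J(z)$. Both are local coordinates on a transversal to the orbit, so $J$ is analytic.

*Expansion.* We have $\dot h=-\mu x_2(x_3-1)$. When $\mu=g=0$, the point $z$ is constant, $J$ is the identity, and $\int x_2\,dt=\int\dot p\,dt=\ell$. Smoothness in $\mu$ gives (7.2). ∎

**Lemma 7.2.** *For every compact interval $\mathcal I\subset(0,1)$ and all small enough $\mu>0$, the map $J$ is lopsided on $\mathcal I$.*

*Proof.* On $C_I$, the function $x_3-1$ takes both signs, and $\partial_\theta x_3=x_3(x_4-1)/\omega$ has exactly two zeros, both simple. The lengths of the two arcs they bound are proportional to $\int du_3/|x_4-1|$, taken over the same range of $u_3$.

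For given $u_3$, let $1+s_+$ and $1-s_-$ be the two values of $x_4$. They satisfy
$$s_+-\log(1+s_+)=-s_--\log(1-s_-).$$
Since $s-\log(1+s)<-s-\log(1-s)$ for $0<s<1$, we have $s_+>s_-$. Thus the longer arc is the one where $x_4<1$, and there $\partial_\theta x_3<0$. All the conditions of Definition 2.1 now follow from (7.2) and $h'>0$. ∎

Lemma 7.1 gives no information near $\partial\mathbb D$, where orbits may even become tangent to $\{p=0\}$. We enclose these tangencies inside an invariant torus.

We use Moser's small twist theorem [9]. Consider annulus maps
$$(\vartheta,\rho)\mapsto\big(\vartheta+\gamma(a(\rho)+F_1),\ \rho+\gamma F_2\big),\qquad a'\ne0,$$
under which every essential closed curve meets its image. The theorem gives an essential invariant curve whenever $F_1,F_2$ are small in a fixed $C^r$ norm, with a threshold independent of $\gamma\in(0,1]$.

**Lemma 7.3.** *For small $\mu$, and then small $g$, the level $\{H=1\}$ contains an invariant solid torus of Liouville measure $O(\sqrt g)$ whose complement $\mathcal O$ has the following properties.*

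1. *Every orbit in $\mathcal O$ crosses $\Sigma$, with return times at most $C/g$, where $C$ is independent of $\mu$ and $g$.*
2. *On $\Sigma\cap\mathcal O$, the first five derivatives of $P^{\pm1}$ are at most $g^{-W}$, for an absolute constant $W$.*

*Proof.* Put $\hat q=q+\log g$ and $\hat p=p/\sqrt g$. Over bounded sets of $(\hat q,\hat p)$, the level is a graph $I=1+o(1)$. With $\gamma=\sqrt g/(\mu\omega(1))$, the equations become
$$\frac{d\hat q}{d\theta}=\gamma(\hat p+o(1)),\qquad\frac{d\hat p}{d\theta}=\gamma\big(V(\theta,1)e^{-\hat q}-1+o(1)\big),$$
in every $C^r$ norm. The period map preserves area. It differs by $o(\gamma)$ from the time $\gamma$ map of
$$\bar H=\hat p^2/2+\hat q+\bar Ve^{-\hat q},\qquad\bar V=\int V(\theta,1)\,d\theta.$$

The period of $\bar H$ tends to infinity with the energy, so there are twist annuli at arbitrarily high energies. Fix one surrounding a neighborhood of the box
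$$|\hat p|\le1,\qquad1/(2V_1)\le e^{-\hat q}\le4/V_0.\tag{7.4}$$
Area preservation gives the intersection property. Moser's theorem yields an invariant solid torus containing the box. Its measure is $O(\sqrt g)$, since $dq\,dp=\sqrt g\,d\hat q\,d\hat p$.

*Returns.* Outside (7.4), every zero of $p$ either lies in $\Sigma$ or has $w>4g/V_0$. Between zeros of $p$, the coordinate $q$ is monotone and $dU(p)/dq=wV-g$. We distinguish three zones.

- If $w\ge2g/V_0$, then $\dot p\ge wV_0/2\ge g$.
- If $g/(2V_1)\le w\le2g/V_0$, then $|p|\ge\sqrt g$. This zone has bounded width in $q$.
- If $w\le g/(2V_1)$, then $\dot p\le-g/2$.

As $p$ is bounded, each passage through a zone takes time at most $C/g$. This proves (1).

Consider half a return. In the first zone $U(p)\ge V_0(w_{\max}-w)/2$, and in the third $U(p)\ge g(q_{\max}-q)/2$. Moreover $|\dot q|\ge c\sqrt{U(p)}$. The contributions of these two zones to $\int\sqrt w\,dt$ are therefore bounded by constant multiples of
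$$\int_0^\infty\frac{e^{-s/2}\,ds}{\sqrt{1-e^{-s}}}\qquad\text{and}\qquad\sup_{b>0}\int_0^b\frac{e^{-s/2}\,ds}{\sqrt{b-s}}.$$
The middle zone also contributes a bounded amount. Thus $\int\sqrt w\,dt\le C$ over a return.

*Derivatives.* For returns starting in $\{h\le1/2\}$, Lemma 7.1 gives the required bounds on $P$. Along any return, $h$ changes by at most $C\mu\int w\,dt\le C\mu$. So the remaining returns stay in $\{h\ge1/4\}$, where we use the coordinates $(\theta,I)$.

For a solution of the variational equation put $X=|\delta q|+|\delta\theta|$ and $Y=|\delta p|+|\delta I|$. By (7.1),
$$|\dot X|\le C(Y+wX),\qquad|\dot Y|\le Cw(X+Y).$$
With $\varsigma=\sqrt{w+g^2}$, it follows that
$$\Big|\frac d{dt}\log(Y+\varsigma X)\Big|\le C\varsigma+\frac{|\dot\varsigma|}\varsigma.$$

Over a return, $\int\varsigma\,dt\le C$, and the total variation of $\log\varsigma$ is at most $2\log(C/g)$. The linearized flow between any two times of the return is therefore at most $Cg^{-3}$.

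Variation of constants bounds the derivatives of the flow of orders two to five by absolute powers of $1/g$. Since $|\dot p|=\partial_qH\ge g/2$ on $\Sigma$, implicit differentiation gives such bounds for $P$. They pass to $P^{-1}$ because $\det DP=1$. ∎

**Theorem 7.4.** *There is an absolute $W$ such that, for every small $\mu>0$ and every sequence $g\to0$, the maps*
$$f_k=A^-\circ P\circ(A^-)^{-1}\quad\text{on}\quad\Omega_k=A^-(\Sigma\cap\mathcal O)$$
*form a $W$-admissible sequence. This remains true if each Hamiltonian $H$ is replaced by any element of a suitable $C^\infty$ neighborhood $\mathcal U_g$ of $H$.*

*Proof.* We have $A_k^{-1}f_k=(A^+)^{-1}P(A^-)^{-1}$, and $h=1-o(1)$ on the solid torus. So Lemma 7.1 gives Definition 2.4(b). On $\Sigma$ we have $1-h\ge g$, so the derivatives of $A^\pm$ on the relevant circles are bounded by absolute powers of $k$. Lemma 7.3 then gives Definition 2.4(a).

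Now fix $g$. The hypotheses of Moser's theorem are open. Our other estimates concern orbit segments of length at most $C/g$ which avoid (7.4), while $\mathcal O$ avoids a neighborhood of that box. They therefore persist under small enough perturbations of $H$. The section is still defined by $p=0$, so the area form in $z$ is unchanged. Choose $\mathcal U_g$ so small that the change in $A_k^{-1}f_k$ tends to zero, in $C^5$ on compact sets, as $g\to0$. ∎

*Proof of Theorem A.* Given $\varepsilon'>0$, take $\kappa$ from Theorem 2.5 for $\varepsilon'$ and the absolute constant $W$. By Lemma 7.2, for small $\mu$ the map $J$ is lopsided on an interval of length greater than $1-\kappa$.

For all small $g$ and all Hamiltonians in $\mathcal U_g$, the return map then has a positive exponent outside a set of area $2\varepsilon'$. Otherwise a sequence of counterexamples would contradict Theorems 2.5 and 7.4. Since return times are bounded, the corresponding orbits of the flow are chaotic.

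On $\mathcal O$, Liouville measure is a fixed multiple of area times time. Return times are at most $C/g$. On $\{h\le1/2\}$ they are at least $c/g$, with $c$ and $C$ independent of $\mu$. The non-chaotic proportion of the level is thus at most $C'\varepsilon'+o(1)$, with $C'$ absolute. Choose $\varepsilon'$ accordingly.

Finally, $B$ is invertible, so a linear change of coordinates close to the identity takes any nearby skew-symmetric $\tilde B$ to $B$. ∎

## 8. Examples

We now prove Theorem B. Fix a chain (1.2) as in Theorem A with $\varepsilon=1/2$, and denote its data by $B$, $x^*$ and $H$.

### 8.1. Four species

Theorem A applies to all systems (1.1) near this chain. Adding small constants to the Hamiltonian shows that it applies to an interval of energy levels. By Fubini's theorem, the chaotic set has positive volume. This proves (1).

### 8.2. Symmetric zero-sum games

Consider $\dot y_i=y_i(Ay)_i$ on the simplex, with indices $0\le i<n$. Assume that $A$ is skew-symmetric and $Ay^*=0$ for an interior point $y^*$. In the coordinates $v_i=\log(y_i/y_0)$ the system is $\dot v=B_A\nabla H_A$, where
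$$(B_A)_{ij}=a_{ij}-a_{i0}-a_{0j},\qquad H_A=\log\Big(1+\sum_{i\ge1}e^{v_i}\Big)-\sum_{i\ge1}y_i^*v_i.$$
Every pair $(B_A,y^*)$ occurs. Indeed, take $A=R^TB_AR$, where $(Ry)_i=y_i-y_i^*\sum_jy_j$ for $i\ge1$. In particular $A$ and $B_A$ have the same rank.

Let $n=5$, $B_A=B$, and $y_i^*=sx_i^*$ for $1\le i\le4$, with $s>0$ small. Put $v_i=u_i+\log s$. Up to an additive constant,
$$s^{-1}H_A=s^{-1}\log\Big(1+s\sum_ie^{u_i}\Big)-\sum_ix_i^*u_i.$$
As $s\to0$, this converges to $H+3$ in $C^\infty$ on compact sets. Theorem A therefore applies for small $s$, after a constant change of time. It also applies to all nearby skew-symmetric matrices, since their one-dimensional kernels vary continuously. This proves (2).### 8.3. Bimatrix zero-sum games

Consider a zero-sum $3\times3$ game with payoff matrix $A$ and an interior equilibrium. The same coordinates for each player give a Hamiltonian which is the sum of two functions of the form $H_A$. The Poisson matrix is
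$$\begin{pmatrix}0&Q\\-Q^T&0\end{pmatrix},\qquad Q_{ij}=a_{ij}-a_{i0}-a_{0j}+a_{00}.$$
Every $Q$ and every interior equilibrium occur: take $A=R_1^TQR_2$, with $R_1,R_2$ defined as above.

The matrix $B$ has this block form for the partition $\{1,3\}$, $\{2,4\}$, with $Q$ invertible. Rescaling both players as in Section 8.2 again gives convergence to (1.2). Since $Q$ is invertible, nearby games have nearby interior equilibria. This proves (3).

### 8.4. More strategies

Take a game from Section 8.2 and replace one strategy by $n-4$ identical copies. The resulting matrix has rank four. Its symplectic leaves are the affine spaces $v+\operatorname{range}B_A$. On each leaf the ratios between the copies are constant, and the system is affinely conjugate to the original one.

Among matrices of rank four, the kernel and range vary continuously. Hence Theorem A applies on an open set of leaves and energies, for all nearby matrices of rank four. Fubini's theorem proves (4). ∎

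**Remark 8.1.** A skew-symmetric $6\times6$ matrix with an interior equilibrium has rank at most four. So (4) gives an open set among all zero-sum replicator systems on $\Delta^5$ with an interior equilibrium. This is the class containing Example 2 of [2].

## 9. Conclusions and Further Work

Chaotic orbits can robustly occupy most of an energy level of a conservative population model. By Lemma 7.3, the same level contains an invariant solid torus, so the flow on it is not ergodic.

Our thresholds on $\mu$ and $g$ are not explicit. We do not decide whether the two particular examples of [2], or the rock–paper–scissors games of [13], have positive metric entropy. We also do not answer the questions of [2] about generic piecewise linear maps.

Two extensions seem especially relevant. The first is to treat all large energies of a fixed game. There the Poincaré maps approach the piecewise linear maps of [2], and Lemma 2.2 would need a substitute based on their discontinuities. The second is to treat open sets of systems of rank greater than four, for which the planar inequality (2.6) is no longer available.
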